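\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tri}{\operatorname{tri}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\st}[2]{\medskip\noindent\textbf{#1.} \emph{#2}\par\medskip}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\eop}{\hfill$\blacksquare$\par\medskip}
\title{SCALAR CURVATURE PINCHING AND DIFFERENTIABLE STRUCTURES OF SUBMANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\begin{document}
\maketitle

\begin{abstract}
Let $n$ be sufficiently large and $0<k\le n/2$. We prove that a compact $n$-manifold admits a Euclidean immersion, in some codimension, with $S<\frac{n^2H^2}{n-k}$ if and only if it is diffeomorphic to the boundary of a handlebody whose handles have index less than $k$. Here $S$ is the squared norm of the second fundamental form and $H$ is the mean curvature. It follows that a homotopy sphere in a space form $F^{n+p}(c)$, $c\ge0$, with scalar curvature $R>n(n-2)(c+H^2)$ is diffeomorphic to the standard sphere. Milnor's exotic spheres show that $n(n-2)$ cannot be replaced by $n(n-2)-3$.
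\end{abstract}

\section{Introduction}

A central question in submanifold geometry is how far a pointwise curvature bound determines the differentiable structure. Let $M^n$ be a compact submanifold of the simply connected space form $F^{n+p}(c)$, $c\geq0$. Write $S$ for the squared norm of its second fundamental form, $H$ for its normalized mean curvature and $R$ for its scalar curvature. Lawson and Simons \cite{LS} showed that a bound on $S$ excludes stable currents and so kills homology. Their method led to the following theorem of Shiohama and Xu \cite{SX}.

\st{Theorem A}{Let $M$ be oriented and $n\ge4$. If
$$S<\alpha(n,H,c):=nc+\frac{n^3H^2}{2(n-1)}-\frac{n(n-2)}{2(n-1)}\sqrt{n^2H^4+4(n-1)cH^2},$$
then $M$ is homeomorphic to $S^n$.}

In Euclidean space the natural scale of conditions is
\begin{equation}\label{pinch}
S<\frac{n^2H^2}{n-k},\qquad 0<k\le\frac n2 .
\end{equation}
Its homological consequences were studied by Howard--Wei \cite{HW} and Vlachos \cite{V1,V2}. For hypersurfaces, (\ref{pinch}) is a partial convexity condition, and such conditions are tied to handlebodies by Morse theory \cite{Sha}. In higher codimension there is no enclosed region to work with. The case $k=1$ was settled by Andrews--Baker \cite{AB} and Xu--Gu \cite{XG1}, and the case $k=2$ by Lynch--Nguyen \cite{LN}; see \cite{Ly} for lower dimensions.

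\st{Theorem B}{Let $c=0$. If (\ref{pinch}) holds with $k=1$ and $n\ge4$, then $M$ is diffeomorphic to $S^n$. If it holds with $k=2$ and $n\ge8$, then $M$ is diffeomorphic to $S^n$ or to a connected sum of $S^{n-1}$-bundles over $S^1$.}

For the Ricci curvature, Xu and Gu \cite{XG} obtained a sharp topological result.

\st{Theorem C}{If $n\ge4$ and $Ric_M>(n-2)(c+H^2)$, then $M$ is homeomorphic to $S^n$.}

They conjectured that $M$ is in fact diffeomorphic to $S^n$. The weak inequality was analysed, up to homeomorphism in the spherical case, by Dajczer--Vlachos \cite{DV} and Ge--Tao--Zhou \cite{GTZ}.

The trace of the hypothesis of Theorem C is $R>n(n-2)(c+H^2)$. For $c=0$ this is exactly the endpoint $k=n/2$ of (\ref{pinch}). We show that in large dimensions this scalar inequality alone governs the differentiable structure. Theorem 4.1 classifies the manifolds satisfying (\ref{pinch}) up to diffeomorphism, for every $k\le n/2$: they are the boundaries of handlebodies with handles of index less than $k$. Theorem 4.2 deduces that no exotic sphere satisfies $R>n(n-2)(c+H^2)$. In particular, Theorems A and C hold with diffeomorphism in large dimensions. The dimension threshold is absolute, but we have not computed it.

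The proof uses a Ricci flow with surgery along all cylinders $S^d\times\mathbb R^{n-d}$ with $d>n/2$. A convex pinching function built from the Gauss equation forces the singularities to be cylindrical. A lower bound for Perelman's entropy, which comes from the immersion, rules out quotients of cylinders.

Several ideas are borrowed. Surgery along $S^{n-1}\times\mathbb R$, including the bending of the metric, goes back to Hamilton \cite{H2}; see \cite{B1,BT} for higher dimensions. An invariant cone with $S^{n/2}\times S^{n/2}$ on its boundary was announced by B\"ohm and Wilking (see \cite{RS}). The gradient estimate is modelled on Huisken--Sinestrari \cite{HS}. The entropy bound refines Brendle's proof of the logarithmic Sobolev inequality \cite{B2}; compare \cite{Ph}. Entropy was carried through three-dimensional surgeries by Zhang \cite{Z}. For mean convex hypersurfaces, a flow with a different kind of surgery along general cylinders is due to Sz\'ekelyhidi \cite{Sz}.

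Section 2 contains the algebraic estimates, the entropy bound and the construction of pinched immersions. Section 3 constructs the flow with surgery. Section 4 proves the main theorems and discusses their sharpness.

\section{Notations and lemmas}

Throughout, $M^n$ is compact, connected and without boundary, and $n\ge n_0$ for a sufficiently large absolute constant $n_0$. In Lemmas 2.3 and 2.4, the symbols $O$ and $o$ refer to $n\to\infty$ and are uniform in all other data. A \emph{$k$-handlebody} is a compact $(n+1)$-manifold built from handles of index less than $k$. For a submanifold with second fundamental form $h$, put $\xi=\frac1n\tr h$, $H=|\xi|$ and $S=|h|^2$. The Gauss equation gives
\begin{equation}\label{gauss}
R=n(n-1)c+n^2H^2-S .
\end{equation}

Matrices carry the Hilbert--Schmidt norm $|\cdot|$, and $\|\cdot\|$ is the operator norm. For algebraic curvature tensors put $\la T,T'\ra=\frac12\sum T_{ijkl}T'_{ijkl}$, and let $T_W$ be the Weyl part of $T$. The map $X\mapsto(\sum_{j,l}T_{ijkl}X_{jl})_{ik}$ restricts to self-adjoint operators $\mathring T$ on symmetric matrices and $\hat T$ on skew matrices. Thus $\hat T$ is the curvature operator, $\mathring TI$ is the Ricci tensor, and
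\begin{equation}\label{norms}
\tr\mathring T^2=\tfrac32|T|^2,\qquad \tr\hat T^2=\tfrac12|T|^2 .
\end{equation}
For symmetric $A$ put $(A\wedge A)_{ijkl}=A_{ik}A_{jl}-A_{il}A_{jk}$, and define $A\wedge B$ by polarization. The two operators of $A\wedge A$ are $X\mapsto\la A,X\ra A-AXA$ and $K\mapsto AKA$. We have
$$\la T,A\wedge B\ra=\la\mathring TA,B\ra,\qquad \la A\wedge A,B\wedge B\ra=\la A,B\ra^2-\tr(ABAB),$$
and hence $\|\mathring T\|\le|T|$.

Put $\Box=\partial_t-\Delta$. Under the Ricci flow, in moving frames, $\Box Rm=2Q(Rm)$ and $\Box R=2|Ric|^2$, where $Q(T)$ has curvature operator $\hat T^2+\hat T^\#$ \cite{H1,BW}. In components,
$$Q(T)_{ijkl}=\sum_{p,q}\big(\tfrac12T_{ijpq}T_{klpq}+T_{ipkq}T_{jplq}-T_{iplq}T_{jpkq}\big).$$
So $\la Q(T),T'\ra=\tri(T,T,T')$ for the symmetric trilinear form
$$\tri(T,T',T'')=\tr(\mathring T\mathring T'\mathring T'')+3\tr(\hat T\hat T'\hat T'').$$
Write $AB=Y+K$ with $Y$ symmetric and $K$ skew. The compositions of $X\mapsto ABXBA$ with $\mathring T$ and $\hat T$ have traces $\frac12(3\la\hat TK,K\ra-\la\mathring TY,Y\ra)$ and $\frac12(\la\hat TK,K\ra+\la\mathring TY,Y\ra)$. Therefore
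\begin{align}\label{AB}
\tri(A\wedge A,B\wedge B,T)={}&\la A,B\ra\la\mathring TA,B\ra-\la\mathring TA,BAB\ra-\la\mathring TB,ABA\ra\nonumber\\
&+\la\mathring TY,Y\ra+3\la\hat TK,K\ra .
\end{align}

\st{Lemma 2.1}{Put $L_A(T,T')=\tri(A\wedge A,T,T')-\la\mathring TA,\mathring T'A\ra$. Then $L_{A+\lambda I}=L_A$ for all $\lambda\in\mathbb R$. If $|A|=1$, then
$$L_A(T,T)\le\tfrac12\big(|T|^2-\la\mathring TA,A\ra^2\big).$$}

\pf Let $A=\operatorname{diag}(a_i)$. For a quadruple $(i,j,k,l)$ put $T_1=T_{ijkl}$, $T_2=T_{iklj}$, $T_3=T_{iljk}$, so that $T_1+T_2+T_3=0$. Put
$$p_1=a_ia_j+a_ka_l,\qquad p_2=a_ia_k+a_ja_l,\qquad p_3=a_ia_l+a_ja_k,$$
with mean $\bar p$. The definition gives $L_A(T,T)=\frac14\sum a_ia_k[3T_2^2-(T_1-T_3)^2]$. Averaging over permutations of the indices, we get
$$L_A(T,T)=\frac14\sum_{i,j,k,l}\sum_{s=1}^3(p_s-\bar p)T_s^2,\qquad |T|^2=\frac16\sum_{i,j,k,l}\sum_{s=1}^3T_s^2 .$$
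Since $p_1-p_2=(a_i-a_l)(a_j-a_k)$, and similarly for the other differences, the first claim follows.

Now compare the two sums quadruple by quadruple. For distinct indices the ratio is at most $\frac12\sqrt J$, where $J=\frac12\sum_{s<s'}(p_s-p_{s'})^2$. Subtract from the four eigenvalues their mean. Their elementary symmetric functions then satisfy $J=e_2^2+12e_4\le\frac14+\frac{12}{16}=1$. For a quadruple of type $(i,j,i,l)$ the ratio is $-\frac12(a_i-a_j)(a_i-a_l)$. This is at most $\frac14$, and is nonpositive if $j=l$. Hence $L_A(T,T)\le\frac12(|T|^2-\sum T_{ijij}^2)$. Finally, $\la\mathring TA,A\ra^2=(\sum T_{ijij}a_ia_j)^2\le\sum T_{ijij}^2$.\eop

Polarizing the first claim, we obtain, for symmetric $P$ and a Weyl tensor $W$,
\begin{equation}\label{PW}
\tri(P\wedge I,W,T)=\tfrac12\la\mathring WP,\mathring TI\ra .
\end{equation}

\st{Lemma 2.2}{Every algebraic curvature tensor satisfies $\tri(T,T,T)\le1.3|T|^3$.}

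\pf Let $T$ maximize $\tri(T,T,T)$ on the unit sphere, with value $\mu$. Then $Q(T)=\mu T$. Suppose $\mu\ge1.3$, and let $\lambda\le1$ and $\hat\lambda$ be the largest eigenvalues of $\mathring T$ and $\hat T$.

Lemma 2.1, applied to an eigenvector for $\lambda$, gives $\mu\lambda\le\frac12(1+\lambda^2)$. Hence $\lambda<0.47$.

Let $b_a$ be an orthonormal eigenbasis of $\hat T$ in $\Lambda^2\mathbb R^n=\mathfrak{so}(n)$, normalized by $|e_1\wedge e_2|=1$, with eigenvalues $\lambda_a$ and $\lambda_1=\hat\lambda$. Since $|[b_1,b_a]|^2\le2$,
$$\mu\hat\lambda=\hat\lambda^2+\frac12\sum_{a,a'}\lambda_a\lambda_{a'}\la[b_1,b_a],b_{a'}\ra^2\le\hat\lambda^2+\sum_{a>1}\lambda_a^2=\frac12 .$$
Hence $\hat\lambda<0.39$. By (\ref{norms}), $\mu\le\frac32(0.47+0.39)<1.3$, a contradiction.\eop

We now define the pinching function. Put $\kappa=\frac43$ and
$$\mathcal D=\{T:\ \mathring T\le\mathrm{id},\ |T_W|\le\kappa\},\qquad N(Rm)=\max_{T\in\mathcal D}\la Rm,T\ra,\qquad \psi=\frac{N(Rm)}R ,$$
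where $R>0$. The set $\mathcal D$ is compact, because $\tr\mathring T=-\frac12\la\mathring TI,I\ra\ge-\frac n2$ on it. So $N$ is convex, Lipschitz, positively homogeneous and $O(n)$-invariant. For a Euclidean submanifold $Rm=\sum A_\alpha\wedge A_\alpha$, where the $A_\alpha$ are the shape operators, and hence
\begin{equation}\label{NS}
N(Rm)\le S .
\end{equation}
Let $P_d$ be an orthogonal projection of rank $d\ge3$, and let $C_d=P_d\wedge P_d$ be the curvature tensor of $S^d\times\mathbb R^{n-d}$. Since $C_d/(d-1)\in\mathcal D$, we have
$$\psi(C_d)=\psi_d:=\frac1{d-1},\qquad\text{and always}\quad\psi\ge\psi_n .$$

\st{Lemma 2.3}{Suppose $R>0$ and $\psi<\frac2{n-2}$. If $T\in\mathcal D$ and $\la Rm,T\ra=N(Rm)$, then
$$\mathcal G:=\psi|Ric|^2-\la Q(Rm),T\ra\ge0,$$
with equality only if $Rm$ is a multiple of some $C_d$, $d>n/2$. Moreover $|Rm|\le\frac{2R}{n-2}$, and the traceless Ricci tensor satisfies $n|Ric_0|^2\le(1+o(1))R^2$.}

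\pf \emph{Step 1: a normal form.} Since $0$ is interior to $\mathcal D$, Lagrange multipliers give
$$Rm=\sum A_\alpha\wedge A_\alpha+eT_W,\qquad\mathring TA_\alpha=A_\alpha,\qquad e\ge0,$$
with $e=0$ unless $|T_W|=\kappa$. Rotate the $A_\alpha$ so that all but the first are traceless, and rescale so that the first is $A=I+U$ with $\tr U=0$. Put
$$u=|U|^2,\qquad b=\sum_{\alpha>1}|A_\alpha|^2,\qquad\sigma=n+u+b,\qquad\epsilon=e\kappa^2 .$$
Then $R=n^2-\sigma$ and $N=\sigma+\epsilon$. Also $Ric=nA-\Lambda$, where $\Lambda=\sum A_\alpha^2$. The hypothesis becomes
$$w:=n-u-b-(1-\tfrac2n)\epsilon>0 .$$
In particular $|\Lambda|\le\sigma<2n$ and $n\le u+b+w+\epsilon\le n+4$. The last two assertions follow from $|Rm|\le N$ and $|Ric_0|\le n^{3/2}+2n$.

Write $T=T_W+P\wedge I$. Taking the inner product of $\mathring TA=A$ with $P$ gives
$$\tfrac{n-2}2|P|^2+\tfrac12\tr P\,(\tr P+\la P,U\ra)-\tr(P^2U)=\la A-\mathring T_WU,P\ra .$$
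The left side is at least $(\frac{n-2}2-\frac n8-\sqrt n)|P|^2$, so $|P|=O(n^{-1/2})$. Thus the quadratic forms of $T$ and $T_W$ differ by $o(1)$ on unit traceless symmetric matrices and on unit skew matrices.

For orthonormal symmetric $X,X'$ we have $|X\wedge X+X'\wedge X'|^2\le2$. If both were traceless and fixed by $\mathring T$, we would get $2-o(1)\le\kappa\sqrt2$, which is false. Hence
$$Rm=A\wedge A+B\wedge B+eT_W,\qquad\tr B=0,\quad|B|^2=b,\quad\mathring TB=B .$$

\emph{Step 2: expansion.} Put $Rm_1=A\wedge A+B\wedge B$ and $K=\frac12[U,B]$. By (\ref{AB}) and $\mathring T\le\mathrm{id}$,
$$\tri(Rm_1,Rm_1,T)\le|A|^4+b^2+2\la U,B\ra^2-|\Lambda|^2+6|K|^2+6\la\hat TK,K\ra .$$
For traceless $X$, (\ref{PW}) gives $L_X(T_W,P\wedge I)=O(|P||X|^2)$. Lemma 2.1 and the inequality $\lambda-\frac12\lambda^2\le\frac12$ then yield
\begin{align*}
\tri(Rm_1,T_W,T)&=\sum_{X=U,B}\big(\la\mathring T_WX,X\ra+L_X(T_W,T)\big)\\
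&\le\big(\tfrac12(1+\kappa^2)+o(1)\big)(u+b).
\end{align*}
By (\ref{PW}) and Lemma 2.2, $e^2\tri(T_W,T_W,T)\le0.975\epsilon^2$.

On the other side, put $D=\Lambda-\frac\sigma nA$. Then
$$|\Lambda|^2+\frac\sigma R|Ric|^2=\sigma|A|^2+\frac{n^2}R|D|^2,\qquad\frac{|Ric|^2}R\ge(|A|-2)^2=n+u-o(n).$$
With $\Gamma=ub-\la U,B\ra^2\ge0$, these estimates add up to
\begin{align*}
\mathcal G\ge{}&b(n-u-b)+2\Gamma+|D|^2-6|K|^2-6\la\hat TK,K\ra\\
&+\epsilon\big[n+u-\tfrac{25}{16}(u+b)-0.975\epsilon-o(n)\big].
\end{align*}
Substituting the definition of $w$, we obtain
\begin{equation}\label{G1}
\mathcal G\ge bw+\frac{n\epsilon}{50}+2\Gamma+|D|^2-6|K|^2-6\la\hat TK,K\ra .
\end{equation}

\emph{Step 3: the commutator.} Suppose $K\neq0$, and diagonalize $B_0=B/\sqrt b=\operatorname{diag}(\beta_i)$. Let $V$ be the curvature tensor representing the functional $T'\mapsto\la\hat T'K,K\ra/|K|^2$. Then $|V|^2\le\frac12$ and $q:=\la V,B_0\wedge B_0\ra=\sum\beta_i\beta_jK_{ij}^2/|K|^2$. Pairing $T_W$ with $V+B_0\wedge B_0$ gives
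$$\frac{\la\hat TK,K\ra}{|K|^2}+1\le\kappa\sqrt{\tfrac32+2q}+o(1)\le\tfrac53+\tfrac43q+o(1).$$
Hence
$$6|K|^2+6\la\hat TK,K\ra\le\tfrac72|K|^2+\sum_{i\ne j}(7+8\beta_i\beta_j)K_{ij}^2 .$$
Now $K_{ij}^2\le\frac b4(1-2\beta_i\beta_j)U_{ij}^2$ and $b\sum_{i\ne j}U_{ij}^2\le\Gamma$. Since $(7+8x)(1-2x)<7.6$, the last sum is at most $1.9\Gamma$. So, whether or not $K=0$,
\begin{equation}\label{G2}
\mathcal G\ge bw+\frac{n\epsilon}{50}+\frac\Gamma{10}+|D|^2-\frac72|K|^2 .
\end{equation}

Put $A'=A-\frac\sigma{2n}I$. Then $K=\frac12[A',B]$ and $A'^2+B^2=D+(\frac\sigma{2n})^2I$. Thus
$$|K|^2\le\tr(A'^2B^2)\le\tfrac14(|D|+\sqrt n)^2 .$$
If $|D|\ge20\sqrt n$, this gives $\mathcal G>0$.

Otherwise $\|A'\|^2,\|B\|^2\le21\sqrt n$. The commutator is unchanged if a multiple of $U$ is subtracted from $B$, or a multiple of $B$ from $U$. Hence $u|K|^2$ and $b|K|^2$ are at most $21\sqrt n\,\Gamma$. Also $|K|^2\le21\sqrt n\,b$. Therefore
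$$n|K|^2\le(u+b+w+\epsilon)|K|^2\le21\sqrt n\,(2\Gamma+bw+n\epsilon),$$
and for large $n$ (\ref{G2}) gives $\mathcal G\ge\frac12bw+\frac{n\epsilon}{100}+|D|^2$. If $\mathcal G=0$, then $b=\epsilon=0$ and $A^2=\frac\sigma nA$. So $A$ is a multiple of a projection of rank $n^2/\sigma>n/2$.\eop

For a probability density $\rho$ and $\tau>0$, Perelman's functional \cite{P} is
$$\mathcal W(\rho,\tau)=\int\Big[\tau\Big(\frac{|\nabla\rho|^2}\rho+R\rho\Big)-\rho\log\rho\Big]-n-\frac n2\log4\pi\tau .$$
Its infimum is denoted by $\nu(g)$. On a compact connected manifold with $R>0$, it is attained at some $\tau$ and some smooth positive $\rho$; see \cite[Chapters 6 and 17]{Ch}.

\st{Lemma 2.4}{If $M^n$ is immersed in $\mathbb R^{n+p}$ with $S<2nH^2$, then $\nu(g)\ge-\frac23$.}

\pf Put $a=nH$, so that $R=a^2-S>(1-\frac2n)a^2$. Scale so that $\nu$ is attained at $\tau=1$ and $\rho=e^{-f}$. Write $\mathbb E$ for integration against $\rho$.

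We first show that $a$ cannot be large on a set of appreciable weight. The first variation in $\tau$ and the second variation in $\rho$ give
$$\mathbb E(|\nabla f|^2+R)=\frac n2,\qquad\mathbb E\phi^2\le2\,\mathbb E|\nabla\phi|^2\quad\text{whenever }\mathbb E\phi=0 .$$
Translate so that the position vector has $\mathbb EX=0$. Then $\mathbb E|X|^2\le2n$. The field $Y=\nabla f-n\xi$ satisfies $\mathbb E\la Y,V\ra=\mathbb E\operatorname{div}_MV$ for every ambient field $V$. Taking $V=X/\sqrt{1+|X|^2}$ and using Jensen's inequality, we get $\mathbb E|Y|\ge(n-1)/\sqrt{2n+1}$. So $y=\sqrt{2/n}\,|Y|$ satisfies $\mathbb Ey\ge1-o(1)$ and $\mathbb Ey^2\le\frac n{n-2}$. Consequently
\begin{equation}\label{conc}
\mathbb E|y^2-1|=o(1),\qquad 2a^2/n\le y^2 .
\end{equation}

Next we follow \cite{B2}, keeping a factor that is discarded there. Let $\gamma$ be the centred Gaussian measure of variance $2$ on $\mathbb R$, and put $\chi(x)=(x/n)_+^ne^{n-x}$. As $n\to\infty$, $\chi(n+\sqrt nx)\to e^{-x^2/2}$ uniformly. So there are $\epsilon_n\to0$ such that, for all real $s$,
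\begin{equation}\label{gain}
\int\Big(\frac{s+az}n\Big)_+^nd\gamma(z)=e^{s-n+a^2}\int\chi(s+2a^2+az)\,d\gamma(z)\le e^{s-n+v},
\end{equation}
where $v=a^2+\log\big((1+2a^2/n)^{-1/2}+\epsilon_n\big)$.

Put $\alpha=\mathbb E(|\nabla f|^2+v-\log\rho)$ and solve
$$\operatorname{div}(\rho\nabla u)=\rho\,(\log\rho-|\nabla f|^2-v+\alpha).$$
Then $\Delta u\le\frac14|\nabla u|^2+\log\rho-v+\alpha$. Given $\zeta\in\mathbb R^{n+p}$, minimize $u-\la X,\zeta\ra$. At a minimum, $\zeta=\nabla u+\eta$ with $\eta$ normal and $\nabla^2u-\la h,\eta\ra\ge0$. The Jacobian of the map $(x,\eta)\mapsto\nabla u+\eta$ is the determinant of this matrix, which is at most $(\frac1n\Delta u-\la\xi,\eta\ra)^n$. Integrate the Gaussian density on $\mathbb R^{n+p}$ by the area formula, and use (\ref{gain}) in each normal space:
$$1\le\int_M(4\pi)^{-n/2}e^{-|\nabla u|^2/4}e^{\Delta u-n+v}\le(4\pi)^{-n/2}e^{\alpha-n}.$$
This says that $\nu\ge-\mathbb E(v-R)$.

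The function $\Xi(t)=t+\log((1+t)^{-1/2}+\epsilon_n)$ is increasing and $1$-Lipschitz on $t\ge0$, and $v-R\le\Xi(2a^2/n)$. By (\ref{conc}),
$$\nu\ge-\mathbb E\,\Xi(y^2)=-1+\tfrac12\log2-o(1)>-\tfrac23 .$$\eop

The last lemma adapts the bending construction of Gromov--Lawson \cite{GL} and Lawson--Michelsohn \cite{LM}.

\st{Lemma 2.5}{If $0<k<n$, the boundary of every $k$-handlebody embeds in a Euclidean space with $S<n^2H^2/(n-k)$.}

\pf Put $m=n-k$ and $F(A)=\tr A-\sqrt m\,|A|$. This function is superadditive and Lipschitz, and $F(P_d)>0$ for $d>m$. Embed the handlebody in a Euclidean space, with second fundamental form bounded by $\Lambda$. It suffices to find in its interior a diffeomorphic copy whose boundary has shape operator $A$ with $F(A)>\sqrt m\Lambda$.

We add one handle at a time. For a $0$-handle take a small ball. Suppose $\Omega$ has been constructed, with shape operator $A_0$, and let the next handle have index $i$. Put $d=n-i>m$. We may assume that its core disc leaves $\partial\Omega$ along normal geodesics. Thin tubes about the core satisfy the inequality, so it remains to join such a tube to $\partial\Omega$.

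Let $t$ be the distance from $\Omega$. Let $r$ be the distance in $\partial\Omega$ from the attaching sphere, extended constantly along normals. A curve in the $(r,t)$-plane, with inclination $\theta\in[0,\frac\pi2]$ and curvature $\lambda\ge0$, defines a hypersurface. Since $\nabla^2t=A_0+O(t)$ and $\nabla^2r=r^{-1}(P_d+O(r+t))$, for small $r,t$ it satisfies
$$F(A)\ge F(A_0)-Ct+C^{-1}\frac{\sin\theta}r-C\lambda .$$
So the inequality holds as long as $\lambda\le c_0(1+\sin\theta/r)$, for a small fixed $c_0$.

Start on $t=0$ at a small radius $r_0$ and move towards $r=0$. Bend slightly with $\lambda\le c_0$, and then continue with $\lambda=c_0\sin\theta/r$. Along this part $r^{c_0}\sin\theta$ is constant. So the curve becomes vertical at a positive radius and at height $O(r_0)$. Taper $\lambda$ to zero there and continue with the tube.\eop

\section{Ricci flow with surgery}

This section is intrinsic. We prove the following theorem.

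\st{Theorem 3.1}{Let $n\ge n_0$ and $0<k\le n/2$. If $(M^n,g_0)$ satisfies $R>0$, $\psi<\frac1{n-k-1}$ and $\nu(g_0)\ge-\frac23$, then $M$ is diffeomorphic to the boundary of a $k$-handlebody.}

Let $d_0$ be the least integer greater than $n-k$. Below, $d_0\le d\le n$ and $j=n-d$. Fix $\psi_*<\frac1{n-k-1}$ larger than both $\psi_{d_0}$ and $\max\psi(g_0)$. In this section $c$ and $C$ denote positive constants depending only on $(M,g_0)$ and $k$.

A point is the centre of an \emph{$\epsilon$-neck of type $d$} if it lies on the central sphere of an embedded $S^d\times B^j(1/\epsilon)$ on which the metric, after scaling, is $\epsilon$-close in $C^{[1/\epsilon]}$ to the standard one. Closeness of metrics is always measured at the local scale.

\st{Lemma 3.1}{For each $\delta>0$ there is $\epsilon>0$ with the following property. Suppose every point of a compact set $Z$ is the centre of an $\epsilon$-neck of type $d<n$. Then $Z$ lies in a compact domain $\Omega$ which is the sphere bundle of a Euclidean vector bundle $E$ of rank $d+1$ over a compact $j$-manifold $B$, with possibly empty boundary $Y$. There is a collar $\partial\Omega\times[-1/\delta,1/\delta]$ disjoint from $Z$, with coordinate $z$ positive in $\Omega$, on which $g$ is $\delta$-close in $C^5$ to a connection metric
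$$\bar g=r^2(dz^2+g_Y+g_{S^d}).$$
The function $r$, the metric $g_Y$ and the connection are defined on $Y$. On a ball of radius $1/\delta$ about any point of $Y$, they are $\delta$-close in $C^5$ to a constant, a Euclidean metric and a trivial connection. On $\Omega$ and the collar, $\frac12\min_ZR\le R\le\frac54\max_ZR$.}

\pf Fix a large $L$ and let $\epsilon\to0$.

We first construct canonical fibres. For a map $\iota$ from the round $S^d$ to $M$, let $\mathcal T(\iota)$ be its tension field. Let $\Pi_\iota$ be the spectral projection of its Jacobi operator for the interval $(-\frac12,\frac12)$. Consider the equation
\begin{equation}\label{fibre}
(1-\Pi_\iota)\mathcal T(\iota)=0 .
\end{equation}
On the exact cylinder, the maps $x\mapsto(Ox,y)$, with $O\in O(d+1)$ and $y\in\mathbb R^j$, are harmonic. Since $d\ge3$, their Jacobi fields are exactly the tangent vectors to this family, and all other eigenvalues have absolute value at least $1$. By the implicit function theorem, in each neck the nearby solutions of (\ref{fibre}) with $|y|<10L$ form a family that converges smoothly to the model family as $\epsilon\to0$.

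Equation (\ref{fibre}) does not depend on the neck chart or on the scale of $g$, and it is $O(d+1)$-invariant. Overlapping charts differ by almost isometries of the cylinder, so the local families agree. Together they form a principal $O(d+1)$-bundle over a $j$-manifold $B_0$. Evaluation embeds the associated sphere bundle in $M$, because two fibres that meet lie in a common chart. A partition of unity now gives a metric on $B_0$, a connection and a radius function $r$. In every chart these tend smoothly to the Euclidean metric, the trivial connection and a constant.

We next choose a boundary with small curvature, as in \cite{CG}, by the perturbation scheme of \cite{Do}. Take a function $u$ on $B_0$ equal to $1$ within distance $L$ of the image of $Z$ and to $0$ beyond distance $2L$, with $|\nabla^iu|\le C_iL^{-i}$. Cover its support by balls of radius $L/10$, divided into a bounded number of classes so that the doubles of the balls in one class are disjoint.

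Treat the classes in turn, adding a small multiple of a bump function for each ball. By Sard's theorem and compactness of bounded families of functions, the $i$-th step can achieve $|u-\frac12|+L|\nabla u|\ge c_i$ on the balls of the $i$-th class, with $c_i>0$ independent of $L$. Each perturbation is chosen much smaller than the preceding constants. In the end $|u-\frac12|+L|\nabla u|\ge c$ everywhere.

Put $B=\{u\ge\frac12\}$. The second fundamental form of $Y=\partial B$ and its derivatives are $O(1/L)$, and $Y$ has a normal collar of width $cL$. Trivialize the bundle along normal geodesics by parallel transport. The lemma follows by taking $L$ large and then $\epsilon$ small.\eop

We now describe the surgery. Fix a smooth nondecreasing function $\omega$ that vanishes exactly for $z\le0$ and equals $1$ for $z\ge\frac1{10}$. Let $\varphi$ solve
$$\varphi\varphi''=-\omega(1-\varphi'^2),\qquad\varphi=1\ \text{ for }z\le0 .$$
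The metric $dz^2+\varphi^2g_{S^d}$ closes up in a round cap at some $z=z_1$. It is a hypersurface of revolution $\Sigma\subset\mathbb R^{d+2}$ with principal curvatures $\lambda\ge1$, of multiplicity $d$, and $\omega\lambda$. Its shape operator satisfies
$$(\tr A)^2-d|A|^2=\omega\lambda^2\big(2d-(d-1)\omega\big).$$
By (\ref{NS}), the \emph{model} $\Sigma\times\mathbb R^{j-1}$ has $\psi<\psi_d$ and $R>d(d-1)$ wherever $z>0$.

Put $f=1-\varphi^2$. For a small $z_0>0$, let $\chi(z)$ be a cutoff equal to $1$ for $z\le z_0$ and to $0$ for $z\ge2z_0$. In the setting of Lemma 3.1, remove all of $\Omega$ except the part $0\le z\le z_1$ of the collar. Collapse the fibres at $z=z_1$, and use the metric
$$g'=\chi g+(1-\chi)\bar g-fr^2g_{S^d}.$$
We call this a \emph{$d$-surgery along $Z$}. It replaces $\Omega$ by the disc bundle of $E|_Y$. An $n$-surgery discards the components meeting $Z$; these are necks of type $n$, hence standard spheres.

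\st{Lemma 3.2}{One can fix $z_0$ so that the following holds for all small $\delta$. At every point with $z>0$ we have $R\le R'\le CR$ and $|\nabla^iRm'|\le C(R')^{1+i/2}$ for $i=1,2$. Moreover:\\
$(a)$ if $z\le z_0$, then $R'\le1.1R$ and $\psi'\le\psi-c\log(R'/R)$;\\
$(b)$ if $z\ge z_0$, then $\psi'\le\psi_d-c$.}

\pf Scale so that $r=1$ at the point considered. As $z\downarrow0$ we have $f''\sim2\omega$ and $f,f'=o(f'')$. So for $0<z\le z_0$, in suitable orthonormal frames, $Rm'=Rm+f''V$. Here $V$ is as close as we wish to $V_0=(dz\otimes dz)\wedge P_d$ when $z_0$ and $\delta$ are small.

We have $C_d+V_0=A\wedge A$ with $A=P_d+\frac12dz\otimes dz$, so $\psi(C_d+V_0)<\psi_d$. Consider the convex function $T\mapsto N(T)-\psi(Rm)\operatorname{scal}(T)$. It vanishes at $Rm$, and by continuity it is at most $-c$ at $Rm+V$. Hence it is at most $-cf''$ at $Rm'$. Since $R'-R$ is positive and comparable to $f''$, (a) follows.

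With $z_0$ fixed, $g'$ is $O(\delta)$-close in $C^5$ to the model. This gives the other assertions.\eop

The flow depends on small parameters $\theta,\delta,\eta$, chosen in this order, and on thresholds $K_d$ with
\begin{equation}\label{sep}
K_{d_0-1}=\max R(g_0),\qquad K_{d-1}\le\eta^2K_d .
\end{equation}
A \emph{$d$-time} is a positive multiple of $\ell_d=\theta/K_d$. An \emph{admissible flow} is a Ricci flow starting at $g_0$, with $\psi\le\psi_*$, which is interrupted at $d$-times by $d$-surgeries along subsets of $\{K_d\le R\le4K_d\}$. A $d$-surgery involves only points with $K_d/2\le R\le CK_d$. So, for small $\eta$, surgeries of different types take place in disjoint ranges of $R$.

\st{Lemma 3.3}{On every admissible flow, $|\nabla Rm|\le CR^{3/2}$ and $|\nabla^2Rm|+|\partial_tRm|\le CR^2$. There are also $\beta>0$ and a function $F$ of $Rm$, comparable to $R^{1+\beta}$, with $\Box F\ge cRF$. The constants do not depend on the parameters.}

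\pf Let $W$ be the Weyl tensor, and put
$$G=R^{3/2}-R^{-1/2}\big(\tfrac78n|Ric_0|^2+|W|^2\big).$$
By Lemma 2.3, $\frac1{10}R^{3/2}\le G\le R^{3/2}$. For a tensor $T$ write $DT=\nabla T-\frac{\nabla R}{2R}\otimes T$. Computing the Hessian of $G$ as a function of $Rm$, we find
$$\Box G\ge R^{-1/2}\big(\tfrac74n|DRic_0|^2+2|DW|^2-\tfrac34|\nabla R|^2\big)-CR^{5/2}.$$
A tensor $E_{kij}$ symmetric in $i,j$ satisfies $|E|^2\ge\frac2{n+1}\sum_j(\sum_iE_{iij})^2$. By the Bianchi identity, this trace of $DRic_0$ is $\frac{n-2}{2n}\nabla R-\frac1{2R}Ric_0(\nabla R)$. Since $|Ric_0|/R=O(n^{-1/2})$, for large $n$ we get $\frac74n|DRic_0|^2\ge\frac45|\nabla R|^2$. Hence
$$\Box G\ge cR^{-1/2}|\nabla Rm|^2-CR^{5/2}.$$
Also $\Box|\nabla Rm|\le CR|\nabla Rm|$. So at a new maximum of $|\nabla Rm|/G$ we have $|\nabla Rm|^2\le CR^3$. The same bound holds initially and, by Lemma 3.2, at modified points. This proves the first estimate.

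Put $v_i=|\nabla^iRm|^2/R^{2+i}$. The standard evolution equations now give $\Box v_1\le-Rv_2+CR$ and $\Box v_2\le CR(v_2+1)$. The maximum principle for $v_2+C'v_1$, with $C'$ large, bounds $v_2$ and hence $\partial_tRm$.

Finally take $F=R^{1-2\beta}G^{2\beta}$. By concavity of the geometric mean, $\Box F\ge(\frac2n(1-2\beta)-C\beta)RF$, which suffices for small $\beta$.\eop

Put $\mathcal L=\Box-2\la\nabla\log R,\nabla\,\cdot\,\ra$. At any point, extend a maximizing $T\in\mathcal D$ by radial parallel transport. Then $\la Rm,T\ra/R$ is a smooth lower barrier for $\psi$. By Lemma 2.3,
\begin{equation}\label{Lpsi}
\mathcal L\psi\le-2\mathcal G/R\le0
\end{equation}
in the barrier sense. By compactness, $\mathcal G/R^2$ has a positive lower bound when $\psi$ ranges over a closed subinterval of $[\psi_n,\psi_*]$ containing no $\psi_d$.

Fix a smooth $\zeta:\mathbb R\to[0,1]$ supported in $[\frac32,3]$ with $\zeta(2)=1$. By Lemma 3.3 there is $C_0$ with $4|\mathcal L\zeta(R/K)|\le C_0K$ for all $K>0$, and $|\partial_tR^{-1}|\le C_0$. We fix $\theta=1/(16C_0)$.

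\st{Lemma 3.4}{If $\delta$ is small enough, every admissible flow satisfies $\nu(g(t))\ge-\frac34$. The choice of $\delta$ does not depend on $\eta$ or on the thresholds.}

\pf For $\rho\ge0$ of mass $|\rho|$, put $\mathcal F(\rho,\tau)=|\rho|\,(\mathcal W(\rho/|\rho|,\tau)+0.7)$. The functional $\int\rho\log(\rho/|\rho|)$ is subadditive. So for any partition $\sum\chi_a^2=1$,
$$\mathcal F(\rho,\tau)\ge\sum_a\mathcal F(\chi_a^2\rho,\tau)-4\tau\int\sum_a|\nabla\chi_a|^2\rho .$$

Every compact subset of the model lies isometrically in the product of a long doubly capped cylinder with large circles. This product satisfies $S<2nH^2$, because $d>n/2$. By Lemma 2.4, $\mathcal W\ge-\frac23$ on the model. Under a $C\delta$-small change of metric, with the measure fixed, the coefficient of $\tau$ in $\mathcal W$ changes by a factor $1+O(\delta)$ and the entropy by $O(\delta)$. Hence $\mathcal F\ge0$, for all $\tau$, for densities supported in a region $C\delta$-close to the model.

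After a $d$-surgery, choose a partition with $\sum|\nabla\chi_a|^2\le C\delta^2K_d$ as follows. The function $\chi_0$ vanishes on the caps and equals $1$ away from the caps and collars. Every other $\chi_a$ is supported in a region close to the model. Then
\begin{equation}\label{loss}
\mathcal F(\rho,\tau)\ge\mathcal F(\chi_0^2\rho,\tau)-C\delta^2\tau K_d\,m,
\end{equation}
where $m$ is the mass of $\rho$ on the caps and collars. The density $\chi_0^2\rho$ can be regarded as living on the manifold before surgery.

Take a probability density $\rho_0$ at time $t_0$, and put $\tau(t)=\tau_0+t_0-t$. Evolve $\rho_0$ backwards by the conjugate heat equation, replacing $\rho$ by $\chi_0^2\rho$ at each surgery. Between surgeries $\mathcal F$ is nondecreasing in $t$ \cite{P}, and $\mathcal F\ge0$ at $t=0$. It remains to sum the errors in (\ref{loss}). Fix $d$, write $K=K_d$ and $\ell=\ell_d$, and let $m_i$ be the mass at the $d$-time $t_i\le t_0$.

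Put $y_1=\int R\rho$ and $y_{1+\beta}=\int F\rho$, using the values after surgery at surgery times. For $q=1$ and $q=1+\beta$ we have $y_q'\ge c\int R^{q+1}\rho$, and $y_q$ jumps upwards at surgeries. We claim that
\begin{equation}\label{diss}
K^qm_i\le C\big(y_q(t_i)-y_q(t_i-\ell)\big).
\end{equation}
The discarded part of $m_i$ is bounded by the jump at $t_i$. The retained part $m_i'$ lies in $\{K/2\le R\le5K\}$. Let $\phi$ be a cutoff function of $R/K$, equal to $1$ on this set and supported in $\{K/4\le R\le8K\}$. By Lemma 3.3, $|\frac d{dt}\int\phi\rho|\le CK^{-q}y_q'$ on $(t_i-\ell,t_i)$. If $\int\phi\rho$ takes a value below $m_i'/2$ on this interval, integration gives (\ref{diss}). Otherwise $y_q'\ge cK^{q+1}m_i'$ throughout, which also gives (\ref{diss}).

Since $|\rho|\le1$, H\"older's inequality gives $y_{1+\beta}'\ge c\,y_{1+\beta}^{(2+\beta)/(1+\beta)}$. Hence $y_{1+\beta}(t)\le C(t_0-t)^{-1-\beta}$. By (\ref{diss}), the times with $2^l\ell\le t_0-t_i<2^{l+1}\ell$ contribute at most $C2^{-l\beta}$ to $\sum(t_0-t_i)Km_i$. At most one $t_i$ has $t_0-t_i<\ell$. So this sum is at most $C$. Also $\sum Km_i\le Cy_1(t_0)$. Summing over $d$, we obtain
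$$\mathcal W(\rho_0,\tau_0)\ge-0.7-C\delta^2\Big(1+\tau_0\int R\rho_0\Big).$$
It follows that $\mathcal W(\rho_0,(1+C\delta^2)\tau_0)\ge-0.7-C'\delta^2$. Since $\rho_0$ and $\tau_0$ were arbitrary, the lemma follows.\eop

Fix such a $\delta$, and take $\epsilon$ from Lemma 3.1.

\st{Lemma 3.5}{The following holds if $\eta$ is small enough, for any thresholds satisfying (\ref{sep}). Suppose an admissible flow is defined up to a $d$-time, before surgery, and has satisfied $\psi\le\psi_d+\eta$ wherever $R\ge\eta K_d$. Then at that time every point of
$$Z_d=\{K_d\le R\le4K_d,\ \psi\ge\psi_d-4\eta\}$$
is the centre of an $\epsilon$-neck of type $d$.}

\pf Otherwise there are counterexamples $x_i$ with $\eta_i\to0$. Rescale so that $K_d=1$, and call the final time $0$. Surgeries of other types involve only points where $R$ tends to $0$ or $\infty$. By Lemma 3.3 and the choice of $\theta$, a ball of fixed radius about $x_i$ is untouched during $(-\theta,0]$, and $R$ is bounded above and below on it. Lemma 3.4 gives noncollapsing \cite{P}. So Shi's estimates give a smooth local limit.

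In the limit $\psi\le\psi_d$, with equality at the centre at time $0$. The strong maximum principle and (\ref{Lpsi}) give $\psi\equiv\psi_d$ and $\mathcal G\equiv0$. By Lemma 2.3, $Rm$ is a multiple of $C_d$ at each point. For a local section $v$ of $\ker Ric$, the evolution equation of $Ric$ gives $\sum_aRic(\nabla_av,\nabla_av)=0$. So $\ker Ric$ is parallel. By Schur's lemma, the limit is locally a round cylinder and $R$ is constant in space.

We can therefore repeat the argument about every point of the ball, with the same radius. This yields a complete limit on $(-\theta,0]$, which is a quotient of the shrinking cylinder.

By the bound on $\partial_tRm$, we have $\psi\to\psi_d$ on bounded sets also just after the time $-\theta$. Every point modified by a $d$-surgery lies within bounded distance of a point with $\psi\le\psi_d-c$, by Lemma 3.2(b). Hence, for large $i$, the surgery at time $-\theta$ did not affect any given bounded set. We may now repeat the whole argument at times $-\theta,-2\theta,\dots$, along which $R$ decreases. The initial time is never reached, since there $R\le\eta_i^2$. So the limit is an ancient solution $(S^d\times\mathbb R^j)/\Gamma$, on which $\mathcal W\ge-\frac34$.

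Consider the time at which $S^d$ has Ricci curvature $\frac1{2\tau}$, and the probability density $\rho$ on the cylinder proportional to $e^{-|y|^2/4\tau}$. Then
$$\mathcal W(\rho,\tau)=\log\Big[\Big(\frac{d-1}{2\pi e}\Big)^{d/2}\operatorname{vol}(S^d)\Big]\longrightarrow\frac12\log\frac2e\qquad(d\to\infty).$$
So $\mathcal W(\rho,\tau)<-0.1$, and this remains true after a cutoff at a large multiple of $\sqrt\tau$.

Suppose $1\ne\gamma\in\Gamma$, and push $\rho$ forward to the quotient. This does not increase the gradient term. It replaces $\int\rho\log\rho$ by at least $\int\rho\log(\rho+\rho\circ\gamma)$. Since $|\gamma y|=|y|+O(1)$, the increase is at least $\log2-o(1)$ as $\tau\to\infty$. But $-0.1-\log2<-\frac34$. Hence $\Gamma$ is trivial, which contradicts the choice of the $x_i$.\eop

\noindent\textbf{Proof of Theorem 3.1.} Fix $\eta$ as in Lemma 3.5, small compared with the gaps between the $\psi_d$ and with the constant in Lemma 3.2(b). Then choose a small $\alpha\in(0,1)$, and thresholds with
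$$\big(K_{d-1}/(\eta K_d)\big)^\alpha\le\eta/2 .$$
Run the Ricci flow, and at each $d$-time perform a $d$-surgery along $Z_d$. We show by induction that the flow is admissible and that, for all $d$,
\begin{align*}
(A_d)\qquad&\psi\le\psi_d+\eta/2+(K_{d-1}/R)^\alpha,\\
(B_d)\qquad&\psi\le\psi_d-\eta\quad\text{wherever }R\ge2K_d .
\end{align*}
These hold initially. Condition $(A_d)$ gives $\psi\le\psi_d+\eta$ where $R\ge\eta K_d$. So by Lemma 3.5 each surgery can be carried out.

\emph{Surgeries preserve the conditions.} Consider the points modified by a $d$-surgery. By Lemma 3.2, the inequalities $\psi\le\psi_*$ and $(A_d)$ persist if $\alpha$ is small. For $e<d$, the conditions $(A_e)$ and $(B_e)$ follow from $\psi'\le\psi_d+\eta$. For $e>d$, $(B_e)$ is vacuous, and $(A_e)$ holds because $(K_{e-1}/R')^\alpha\ge C^{-\alpha}\ge\frac12$. Since $Z_d$ has been removed and does not meet the collar, Lemma 3.2 also gives $(B_d)$ and
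\begin{equation}\label{window}
\psi\le\psi_d-4\eta\quad\text{on }\{\tfrac32K_d\le R\le3K_d\}\text{ just after each $d$-time.}
\end{equation}

\emph{The smooth flow preserves the conditions.} The bound $\psi\le\psi_*$ follows from (\ref{Lpsi}). We treat the others in order of increasing $d$.

At a point violating $(A_d)$ we have $R>2K_{d-1}$. So $\psi_d+\eta/2\le\psi\le\psi_{d-1}-\eta$ by $(B_{d-1})$, with upper bound $\psi_*$ if $d=d_0$. There $\mathcal L\psi\le-c(\eta)R$, while $|\mathcal L(K_{d-1}/R)^\alpha|\le C\alpha R$. For small $\alpha$, the maximum principle gives $(A_d)$.

Let $t_1$ be the last $d$-time, or $0$ if there is none. On $\{\frac32K_d\le R\le3K_d\}$ we have
$$\psi\le\psi_d+\eta-4\eta\,\zeta(R/K_d)+C_0\eta K_d(t-t_1).$$
Indeed, the right side is a supersolution of $\mathcal L$, and the inequality holds on the parabolic boundary by $(A_d)$ and (\ref{window}). Surgeries of other types do not meet this region. Since $C_0\theta<2$, we get $\psi\le\psi_d-\eta$ on $\{R=2K_d\}$. The maximum principle on $\{R\ge2K_d\}$ gives $(B_d)$.

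\emph{The flow terminates.} Since always $\psi\ge\psi_n$, condition $(B_n)$ says that $R<2K_n$. So the curvature stays bounded and the flow can always be continued. Surgeries do not decrease $\min R$, and $\Box R\ge\frac2nR^2$. Hence the manifold becomes empty in finite time, after finitely many surgeries.

Finally we undo the surgeries. Suppose the manifold after a $d$-surgery bounds a $k$-handlebody. Glue to this handlebody the disc bundle of $E$ over $B$, along the disc bundle of $E|_Y$. The new boundary is the manifold before surgery. A handle decomposition of $B$ relative to $Y$ shows that we have added handles of index at most $j\le n-d_0<k$. A discarded sphere contributes a $0$-handle. By backward induction, $M$ bounds a $k$-handlebody.\eop

\section{Classification and sphere theorems for submanifolds}

We now return to submanifolds, and begin with the classification that extends Theorem B.

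\st{Theorem 4.1}{Let $n\ge n_0$ and $0<k\le n/2$. A compact manifold $M^n$ admits an immersion into some Euclidean space with
$$S<\frac{n^2H^2}{n-k}$$
if and only if it is diffeomorphic to the boundary of a compact $(n+1)$-manifold built from handles of index less than $k$.}

\pf Given such an immersion, (\ref{gauss}) gives $R>(n-k-1)S$. By (\ref{NS}), $\psi<\frac1{n-k-1}$. Since $S<2nH^2$, Lemma 2.4 gives $\nu\ge-\frac23$. So Theorem 3.1 applies. The converse is Lemma 2.5.\eop

\st{Theorem 4.2}{Let $M^n$, $n\ge n_0$, be a compact submanifold of $F^{n+p}(c)$, $c\ge0$, with
$$R>n(n-2)(c+H^2).$$
Then $M$ is diffeomorphic to the boundary of a handlebody with handles of index less than $n/2$. If $M$ is a homotopy sphere, then it is diffeomorphic to $S^n$.}

\pf If $c>0$, regard $F^{n+p}(c)$ as a round sphere in a Euclidean space. This replaces $H^2$ by $c+H^2$, so we may assume $c=0$. By (\ref{gauss}) the hypothesis is $S<2nH^2$. Theorem 4.1 gives $M=\partial V$, where $V$ has handles of index at most some $j<n/2$.

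Dually, $V$ is obtained from $M\times[0,1]$ by attaching handles of index at least $n+1-j\ge j+2$. So $V$ is connected, and $\pi_i(V)\cong\pi_i(M)$ for $i\le j$. If $M$ is a homotopy sphere, then $V$ is $j$-connected and has the homotopy type of a $j$-dimensional complex. Hence it is contractible. Its boundary is simply connected, so $V$ is a disc by the $h$-cobordism theorem \cite{Sm}.\eop

\st{Corollary 4.1}{Let $M^n$, $n\ge n_0$, be a compact submanifold of $F^{n+p}(c)$, $c\ge0$. Suppose that $Ric_M>(n-2)(c+H^2)$, or that $M$ is oriented and $S<\alpha(n,H,c)$. Then $M$ is diffeomorphic to $S^n$.}

\pf By Theorem C or Theorem A, $M$ is a homotopy sphere. In the first case, the hypothesis of Theorem 4.2 follows by taking the trace. That hypothesis is equivalent to $S<nc+2nH^2$, so in the second case it follows from $\alpha(n,H,c)\le nc+\frac{n^2}{n-1}H^2$.\eop

Both conclusions of Theorem 4.2 fail if the constant is lowered slightly.

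\medskip\noindent Example 4.1. (i) Let $n=2l$. The product $S^l(1)\times S^l(1)\subset\mathbb R^{n+2}$ has $R=n(n-2)H^2$. The boundary of a handlebody with handles of index less than $l$ has $H_l=0$. So the constant in the first assertion of Theorem 4.2 is optimal in even dimensions.

(ii) Let $n\equiv3\pmod4$ and $n\ge7$. Milnor's exotic sphere bounds the $E_8$-plumbing, whose handles have index $0$ and $\frac{n+1}2$; see \cite[Chapter V]{Br}. Apply Lemma 2.5 with $k$ slightly larger than $\frac{n+1}2$. We obtain an embedding with $R>\lambda H^2$ for any prescribed
$$\lambda<n(n-2)-\frac{2n}{n-1}.$$
In particular, the second assertion of Theorem 4.2 is false with $n(n-2)-3$ in place of $n(n-2)$.

\medskip\noindent Remark 4.1. The size of $n$ is used in Lemmas 2.3, 2.4, 3.3 and 3.5. Our arguments give no classification for $n<n_0$, and they do not cover $c<0$.

\medskip The examples above give no reason for a restriction on the dimension, which suggests the following.

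\st{Conjecture}{Theorem 4.1 holds for every $n\ge4$.}

\end{document}
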